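\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{clai}{Claim}
\numberwithin{equation}{section}

\title[Large minimal hypersurfaces for every metric]{Minimal hypersurfaces of unbounded area for every metric}
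\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed Riemannian manifold of dimension $3\leq n\leq 7$ contains connected closed embedded minimal hypersurfaces of arbitrarily large area, with no assumption on the smooth metric. When $n=3$, their Morse index can be taken to tend to infinity as well.
\end{abstract}

\maketitle

\section{Introduction}

We prove that minimal hypersurfaces of large area exist for every smooth metric:

\begin{theo}\label{theo:main}
Let $(M^n,g)$ be any closed Riemannian manifold with $3\leq n\leq 7$. Then $M$ contains connected, closed, smoothly embedded minimal hypersurfaces $\Sigma_j$ with $\area(\Sigma_j)\to\infty$.
\end{theo}

\begin{theo}\label{theo:index}
If $n=3$, the $\Sigma_j$ can be chosen so that $\area(\Sigma_j)\to\infty$ and $\ind(\Sigma_j)\to\infty$.
\end{theo}

From now on $M$ is connected, $k=n-1$, and minimal hypersurfaces are connected, closed and smoothly embedded. We write $\hat\Gamma$ for $\Gamma$ if it is two-sided, and for its two-sided double cover otherwise. We call $\Gamma$ \emph{stable} if $\hat\Gamma$ is stable, and \emph{unstable} if not.

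What is new in both theorems is that $g$ is arbitrary. Chodosh--Mantoulidis \cite{CM:area} proved Theorem \ref{theo:main} for bumpy metrics, using the multiplicity one theorem \cite{CM:AC,Zhou}. Li \cite{Li} showed that for bumpy metrics and $3\leq n\leq7$ the index can be made large at the same time; see also Song--Zhou \cite{SongZhou}. For arbitrary metrics, Song \cite{Song}, building on Marques--Neves \cite{MN}, found infinitely many minimal hypersurfaces. His argument does not show that their areas are unbounded, and for degenerate metrics min-max hypersurfaces can occur with multiplicity \cite{WangZhou}.

The closest earlier work is by Stevens--Sun \cite{SS}. They proved Theorem \ref{theo:main} for analytic metrics, deduced Theorem \ref{theo:index} for analytic metrics of positive scalar curvature, and identified the one configuration that might obstruct Theorem \ref{theo:main} in general. To describe it we need some terminology.

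\begin{defi}
A \emph{slab} is a product $\Sigma\times[a,b]$, with $\Sigma$ closed and connected, carrying a metric $\psi^2dt^2+g_t$ for which the mean curvature $H=\psi^{-1}\partial_t\log d\mu_{g_t}$ is positive, negative or identically zero on each \emph{leaf} $\Sigma\times\{t\}$. We write $H(t)>0$, $H(t)<0$ or $H(t)=0$ accordingly. A minimal leaf $\{t=t_0\}$ is \emph{contracting} on the side $t>t_0$ if $H(t)>0$ for all $t>t_0$ near $t_0$; for the other side, reverse $t$. It is \emph{monotonic} if, for some $\delta>0$, $H$ does not change sign on $(t_0-\delta,t_0)$ and does not change sign on $(t_0,t_0+\delta)$.
\end{defi}

If $\Gamma$ is stable, the inverse function theorem applied to $(w,c)\mapsto(H(\operatorname{graph}w)-c,\int w)$ makes $\hat\Gamma$ the leaf $t=0$ of a slab with leaves of constant mean curvature (cf.\ \cite[Lemma 11]{Song}). Every minimal graph over $\hat\Gamma$ that is small in $C^{2,\alpha}$ is a leaf. For one-sided $\Gamma$, the foliation descends to $M$. We call $\Gamma$ monotonic if it is monotonic in this foliation.

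\begin{theo}[{\cite[Theorems 1.4 and 4.5]{SS}}]\label{theo:SS}
The conclusion of Theorem \ref{theo:main} holds if either
\begin{enumerate}
\item every stable minimal hypersurface in $M$ is monotonic, or
\item $M$ contains a weak core, that is, a compact domain whose boundary is minimal and contracting on the inner side, and whose interior contains no minimal hypersurface with a contracting side.
\end{enumerate}
\end{theo}

In the remaining case the area of the leaves oscillates on a Cantor set, and Stevens--Sun construct metrics for which this happens. Sums of leaves then have too many possible areas for the usual counting arguments. We settle this case with the following statement:

\begin{theo}\label{theo:slab}
Let $N=\Sigma\times[a,b]$ be a slab of dimension $3\leq n\leq7$. Suppose that
\begin{enumerate}
\item both boundary leaves are minimal and contracting on the inner side,
\item every interior minimal leaf has larger area than each boundary leaf, and
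\item no isolated zero of $H$ is a local maximum of the area of the leaves.
\end{enumerate}
Then the interior of $N$ contains a minimal hypersurface which is not a leaf.
\end{theo}

Instead of counting areas, we compute a local Morse homology. Hypothesis (3) makes sums of leaves isolated among all stationary integral varifolds. This lets us deform the metric, without changing their local homology, to one for which the Allen--Cahn solutions near them can be analyzed directly. The outcome is that a $p$-parameter min-max problem can be solved by leaves only if it uses at least $p$ of them. By (2), this costs too much area.

We use the cylindrical ends and cores of Song \cite{Song} and the Allen--Cahn min-max theory of Guaraco and Gaspar--Guaraco \cite{Guaraco,GG}. The invariance of local homology under deformations goes back to Gromoll--Meyer \cite{GM} and Conley, and the sliding method to Berestycki--Nirenberg \cite{BN}. Theorem \ref{theo:index} also needs the fact that surfaces of bounded index have nullity sublinear in the area. This is an analogue of the multiplicity bounds of \cite{JTYZZ} for graphs and \cite{LM} for negatively curved surfaces.

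Theorem \ref{theo:main} is false for $n=2$, as the round sphere shows. We expect Theorem \ref{theo:index} to hold for $4\leq n\leq7$, but we do not prove this. Besides using several three-dimensional results, our proof needs condition \eqref{eq:rigid} below at stable local maxima of the area, where it is automatic only for $n=3$.

\section{Proof of Theorem \ref{theo:slab}}

We will use the compactness theorem of \cite{SchoenSimon,Sharp,ACS}. Minimal hypersurfaces of bounded area and index, for smoothly converging metrics, subconverge to a minimal hypersurface $\Gamma$. The convergence holds in Hausdorff distance, and is smooth (with multiplicity) away from finitely many points. It is smooth everywhere if the hypersurfaces are stable. If $\Gamma$ is unstable, it is smooth with multiplicity one. The area and index bounds pass to $\Gamma$.

\subsection{Leaves are isolated}
For a varifold $V$ in a slab, let $\theta$ be the length of the projection of $\psi^{-1}\partial_t$ to the tangent plane of $V$. Taking the trace of the Lie derivative of the metric over this plane gives
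\begin{equation}\label{eq:div}
\Div_V(\xi(t)\partial_t)=\xi'\theta^2+\xi\psi H+O(|\xi|\theta^2).
\end{equation}
We call a slab \emph{rigid} if there is a constant $C_0$ such that
\begin{equation}\label{eq:rigid}
\sup_{a'\leq t\leq b'}|H|\leq C_0(b'-a')^{3k/2}\quad\text{whenever $a'<b'$ and $H(a')>0>H(b')$.}
\end{equation}
The constants in the next two lemmas depend only on $\Lambda$, $C_0$ and $C^2$ bounds for the geometry.

\begin{lemm}\label{lemm:tilt}
Let $V$ be a stationary integral $k$-varifold of mass at most $\Lambda$. If $\spt V$ meets every leaf of a slab with $a<t<b$, then
\[
\Theta:=\int_{\{a<t<b\}}\theta^2\,dV\geq c(b-a)^{3k/2}.
\]
\end{lemm}
\begin{proof}
The Sobolev inequality $\|f\|_{k/(k-1)}\leq C\|\nabla^Vf\|_1$ holds when the support of $f$ has mass at most some $c_0>0$ \cite{Allard,MS}. Choose $(t_0-3r,t_0+3r)\subset(a,b)$ carrying mass at most $c_0$, with $r\geq c(b-a)$. Put $m_j=\|V\|(\{|t-t_0|<jr\})$. Monotonicity gives $m_1\geq cr^k$. Applying the Sobolev and Cauchy--Schwarz inequalities to cutoff functions of $t$, we get $\Theta\geq cr^2m_j^{2-2/k}/m_{j+1}$ for $j=1,2$. We multiply these and use $m_2\geq m_1$ and $m_3\leq c_0$ to find $\Theta^2\geq cr^4m_1^{3-4/k}\geq cr^{3k}$.
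\end{proof}

\begin{lemm}\label{lemm:thin}
Let $V$ be a stationary integral $k$-varifold of mass at most $\Lambda$, with connected support contained in a slab. Write $t(\spt V)=[a,b]$. If $V$ is not a multiple of a minimal leaf, then $a<b$, and there are $a',b'\in(a,b)$ arbitrarily close to $a,b$ with $H(a')>0>H(b')$. If moreover the slab is rigid, then $b-a\geq c$.
\end{lemm}
\begin{proof}
If $a=b$, the constancy theorem applies. Let $a<b$. If $H\geq0$ on some $(b',b)$, then \eqref{eq:div} with $\xi=(e^{C(t-b')}-1)_+$ shows that $\theta=0$ on $\{t>b'\}$, contradicting Lemma \ref{lemm:tilt}. The same argument works at $a$. Finally, in a rigid slab, $\xi=e^{C(t-a)}-1$ gives
\[
c(b-a)^{3k/2}\leq\int\theta^2\,dV\leq C(b-a)\sup_{a\leq t\leq b}|H|\leq C(b-a)^{3k/2+1}.\qedhere
\]
\end{proof}

\begin{defi}
A \emph{band} is a compact connected domain foliated by closed hypersurfaces, such that:
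\begin{itemize}
\item each leaf has a neighborhood which is a rigid slab, or the quotient of one by a free isometric involution reversing $t$, and the local coordinates agree up to $t\mapsto\pm t+c$;
\item every minimal leaf is monotonic, and no boundary leaf is minimal.
\end{itemize}
A \emph{sum of leaves} is a sum of minimal leaves with positive integer multiplicities.
\end{defi}

Near a one-sided leaf we always compute in the double cover.

\subsection{Allen--Cahn solutions near leaves}
Let $W(u)=\frac14(1-u^2)^2$ on $[-2,2]$, extended to a smooth even function with $1\leq W''\leq C$ outside this interval. Put $\HH(t)=\tanh(t/\sqrt2)$, $\sigma=\int_\RR(\HH')^2$, and
\[
E_\eps(u)=\frac1\sigma\int e_\eps(u),\qquad e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps.
\]
Critical points solve $\eps^2\Delta u=W'(u)$, and satisfy $|u|\leq1$ and $\eps^l|\nabla^lu|\leq C_l$. On compact subsets of an open set where $|u|\geq0.9$, one has $1-|u|+|\nabla u|\leq e^{-c/\eps}$ for small $\eps$. We recall the following results; part (3) is needed only in Section \ref{sec:index}.

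\begin{theo}\label{theo:AC}
Let $u_i$ be critical points of $E_{\eps_i}$ on a closed $n$-manifold, with bounded energy and $\eps_i\to0$. After passing to a subsequence:
\begin{enumerate}
\item \textup{(\cite{HT}, \cite[Appendix B]{Guaraco})} The level sets of $u_i$, weighted by $\sigma^{-1}\eps_i|\nabla u_i|^2$, converge to a stationary integral varifold $V$. The energy measures converge to $\|V\|$, and $|u_i|\to1$ locally uniformly off $\spt V$. This holds in every dimension, and the metric may vary in a smoothly convergent sequence (cf.\ \cite{Mantoulidis}).
\item \textup{(\cite{TW,Guaraco,Gaspar})} If $3\leq n\leq7$ and $\ind(u_i)\leq I$, then $\spt V$ is a disjoint union of minimal hypersurfaces of index at most $I$.
\item \textup{(\cite[Theorems 1.7 and 1.9]{CM:AC})} If also $n=3$, then unstable components are two-sided and have multiplicity one. If all components have multiplicity one, then $\ind(u_i)+\nul(u_i)\leq\ind(\spt V)+\nul(\spt V)$ for large $i$.
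\end{enumerate}
\end{theo}

Let $(Y,h)$ be compact and connected, of dimension $3\leq n\leq7$. We assume that its boundary, which may be empty, is a \emph{mirror}: near each component, $h=dt^2+e^{2\phi(t)}\gamma$ with $t\geq0$, $\phi$ even and $\phi''(0)>0$. The double of $Y$ is then smooth. A critical point of $E_\eps$ on $H^1(Y)$ extends evenly to one on the double, with at most twice the index. A varifold in $Y$ will be called stationary and integral if its double is. A \emph{$p$-interface} is a limit $V$ as above of critical points on $H^1(Y)$ satisfying
\begin{equation}\label{eq:p}
\ind(u)\leq p\leq\ind(u)+\nul(u).
\end{equation}

\begin{lemm}\label{lemm:mirror}
No component of $\partial Y$ is a component of the support of a $p$-interface.
\end{lemm}
\begin{proof}
Suppose one is. Let $\xi(t)\geq0$ equal $1$ near it, and be supported in a small collar that meets no other component. The tensor $S=e_\eps h-\eps\,du\otimes du$ is divergence free, and $\partial_tu=0$ on $\partial Y$. Pairing $S$ with $\xi\partial_t$ gives
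\[
\int_{\{t=0\}}e_\eps+\int\xi\phi'\big(ke_\eps-\eps|\nabla^\top u|^2\big)=-\int\xi'S(\partial_t,\partial_t)\leq e^{-c/\eps},
\]
where $\nabla^\top$ is the gradient along the leaves. Since $k\geq2$, the left side is at least $\eps^{-1}\int\xi\phi'W(u)$. There are points with $|u|<0.9$ and $t\to0$, and $|\nabla u|\leq C/\eps$. So the left side is at least $c\eps^n$, a contradiction.
\end{proof}

\begin{lemm}\label{lemm:model}
Let $U\subset\Int Y$ be a band in which every minimal leaf has a neighborhood where $\psi=1$ and $H$ does not change sign. If a $p$-interface is a sum of leaves of $U$, then it consists of at least $p$ leaves, each two-sided and of multiplicity one.
\end{lemm}
\begin{proof}
Consider one of the leaves, $\{t=0\}$, and a thin slab $\{|t|\leq\delta\}$ which contains no other. Reversing $t$, changing the sign of $u$ and passing to a subsequence, we may assume that $H\leq0$ there and that $u\to-1$ on $\{t<0\}$. The function $w=\HH((t-\tau)/\eps)$ satisfies
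\begin{equation}\label{eq:w}
\eps^2\Delta w=W'(w)+\eps H\HH'\leq W'(w).
\end{equation}

\emph{Sliding from above.} Let $\kappa=e^{-c/\eps}$ with $c$ small. Then $u<w+\kappa$ on the slab when $\tau=-\delta/2$, and on its boundary whenever $|\tau|\leq\delta/2$. The inequality fails somewhere when $\tau=\delta/2$, since there are points near the leaf with $|u|<0.9$. Fix the first $\tau$ for which $u(x)=w(x)+\kappa$ at some point $x$. At $x$,
\[
0\leq\eps^2\Delta(w-u)\leq W'(w)-W'(w+\kappa),
\]
so $|w(x)|\leq0.6$. Hence $t(x)\to0$ and $\tau\to0$.

The function $z=w-u+2\kappa$ satisfies $z\geq\kappa=z(x)$ and $\eps^2\Delta z\leq C|w-u|\leq 3Cz$. Apply the weak Harnack inequality along a chain of balls of radius comparable to $\eps$. It shows that the average of $z$ on $B_\eps(y)$ is at most $Ce^{C\dist(x,y)/\eps}\kappa$. By interpolation, along a subsequence there are $c'>0$ and a fixed ball $B$, centered on the leaf, on which
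\begin{equation}\label{eq:close}
\sum_{l=0}^2\eps^l|\nabla^l(u-w)|\leq e^{-c'/\eps}.
\end{equation}
Thus the leaf has multiplicity one and $u\to1$ on $\{t>0\}$. The leaf is two-sided, since otherwise the lift of $u$ would be invariant under an involution exchanging the two sides. Moreover, \eqref{eq:w} and \eqref{eq:close} give $\eps|H|\HH'\leq Ce^{-c'/\eps}$ on $B$. Letting $\eps\to0$ at fixed small $t$, we see that $H(t)=0$. Decrease $\delta$ so that $H\equiv0$ on the slab.

\emph{Sliding from below.} Choose a small disk $D$ in the leaf, around the center of $B$, and a function $f\geq0$ on the leaf with $\Delta_{g_0}f=-2$ outside $D$. After decreasing $\delta$, we have $D\times[-\delta,\delta]\subset B$, and $\Delta_{g_t}f\leq-1$ outside $D$. Put $\underline w=\HH((t-\tau'-\eps^4f)/\eps)$. Since $|\HH''|\leq C\HH'$, outside $D\times[-\delta,\delta]$ we have
\[
\eps^2\Delta\underline w\geq W'(\underline w)+\tfrac12\eps^5\HH'.
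\]
Let $\kappa'=e^{-c''/\eps}$ with $c''$ small, and decrease $\tau'$ from $\delta/2$ to $\tau$. Initially $\underline w-\kappa'<u$. There is no contact on the boundary of the slab, and none over $D$, by \eqref{eq:close} and $\underline w\leq w$. At any other first point of contact we would have
\[
0\geq W'(\underline w)-W'(\underline w-\kappa')+\tfrac12\eps^5\HH'.
\]
This is impossible where $|\underline w|\geq0.7$ because $W''>0$ there, and impossible elsewhere because $\kappa'\ll\eps^5$. Together with $u\leq w+\kappa$, this proves $|u-w|\leq C\eps^3$ on the whole slab.

\emph{Counting eigenvalues.} Let $Q(v)=\int\eps|\nabla v|^2+\eps^{-1}W''(u)v^2$. For $v$ supported in the slab, decompose $v=v_0\,\HH'((t-\tau)/\eps)+v^\perp$ orthogonally on each line $\{y\}\times\RR$, where $v_0$ is a function on the leaf. The volume form of $g_t$ does not depend on $t$. The operator $-\partial_t^2+W''(\HH)$ is nonnegative, with kernel spanned by $\HH'$ and a spectral gap. Hence
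\[
Q(v)\geq\int c\eps|\nabla_{g_0}v|^2+c\eps^{-1}(v^\perp)^2-C\eps^2v^2.
\]
If $\int v_0=0$, the Poincar\'e inequality on the leaf gives $Q(v)\geq c\eps\int v^2$.

Let $m$ be the number of leaves. Choose smooth $\chi_l\geq0$ with $\chi_0^2+\dots+\chi_m^2=1$, where $\chi_1,\dots,\chi_m$ are supported in the disjoint slabs and $\chi_0$ vanishes near the leaves. For $v\in H^1(Y)$,
\[
Q(v)=\sum_lQ(\chi_lv)-\eps\int v^2\sum_l|\nabla\chi_l|^2,\qquad Q(\chi_0v)\geq\eps^{-1}\int\chi_0^2v^2.
\]
As $\sum|\nabla\chi_l|^2$ vanishes where $\chi_0$ does, it is at most $\frac12\eps^{-2}\chi_0^2+o(1)$. So $Q$ is positive definite on a subspace of codimension $m$, and $p\leq m$ by \eqref{eq:p}.
\end{proof}

\subsection{Min-max needs many leaves}
The energy is even, so it descends to $\mathcal P=(H^1(Y)\setminus\{0\})/\{\pm1\}\simeq\RR\mathbf P^\infty$. We take sublevel sets in $\mathcal P$ and homology with $\ZZ_2$ coefficients. Since $E_\eps(0)\to\infty$, the missing origin plays no role. Set
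\[
c_\eps(p)=\inf\big\{c:H_p(\{E_\eps<c\})\to H_p(\mathcal P)\text{ is nonzero}\big\},\qquad L_p(Y,h)=\liminf_{\eps\to0}c_\eps(p).
\]

\begin{prop}\label{prop:count}
Suppose that $2<L=L_p(Y,h)<\infty$. Let $U_1,\dots,U_J\subset\Int Y$ be bands, which may overlap, but no two of which have a leaf in common. Assume that $p\area(\hat\Gamma)>L+1$ for each of their minimal leaves $\Gamma$. Then there is a $p$-interface, of mass in $[L-1,L+1]$, which is not a sum of leaves of any one $U_j$.
\end{prop}
\begin{proof}
\emph{Step 1: Deforming the bands.} Fix $j$. Since the minimal leaves are monotonic, only finitely many leaves $\{t=t_0\}$ of $U_j$ have $H$ of both signs in every neighborhood. Choose a smooth function $r(t)$ which equals $t_0$ on a short interval around each such $t_0$, has $r'>0$ off these intervals, equals $t$ outside slightly larger ones, and is odd about one-sided leaves. Let $U_j'\subset\Int U_j$ be a compact union of leaves whose interior contains the larger intervals and all minimal leaves. Let $\chi(t)$ be a cutoff function equal to $1$ on $U_j'$ and $0$ near $\partial U_j$. For $s\in[0,1]$ put
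\[
h_{j,s}=\psi_s^2dt^2+g_{r_s(t)},\qquad r_s=(1-s)t+sr,\qquad\psi_s=(1-s\chi)\psi+s\chi
\]
on $U_j$, and $h_{j,s}=h$ elsewhere. The new mean curvature is $\psi_s^{-1}r_s'\cdot(\psi H)\circ r_s$. So $U_j$ remains a band, with \eqref{eq:rigid} uniform in $s$, and its minimal leaves stay in $U_j'$. Neither the values $\area(\hat\Gamma)$ of the minimal leaves nor the possible masses of sums of leaves depend on $s$. We have $h_{j,0}=h$, and Lemma \ref{lemm:model} applies to $h_{j,1}$. Write $E_{j,s}$ for the energy $E_\eps$ of the metric $h_{j,s}$.

\emph{Step 2: Separating the sums of leaves.} Let $q_j$ be a smooth nonnegative quadratic form on $T^*Y$ which has kernel $\RR\,dt$ over $U_j'$, is positive definite elsewhere, and equals $|\cdot|_h^2$ near $\partial Y$. Put
\[
T_j(u)=\frac\eps\sigma\int q_j(du)\,d\mu_h.
\]
If critical points converge to $V$ as in Theorem \ref{theo:AC}(1), then $T_j(u)$ converges to a number $T_j(V)$. It is the integral over $V$ of $q_j$, evaluated on the unit conormal, against a positive weight.

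\begin{clai}
There is $c_1>0$ with the following property. If $V$ is a stationary integral varifold for some $h_{j,s}$, of mass in $[L-1,L+1]$, then either $T_j(V)\geq4c_1$, or $V$ is a sum of leaves of $U_j$. In the second case $T_j(V)=0$, and $T_l(V)\geq4c_1$ for all $l\neq j$.
\end{clai}
\begin{proof}[Proof of the claim]
Suppose that $T_j(V_i)\to0$. By Allard's compactness theorem, a subsequence converges to a stationary integral varifold supported in $U_j'$ with $\theta=0$. By Lemma \ref{lemm:tilt} the limit is a sum of leaves. The supports converge in Hausdorff distance, so Lemma \ref{lemm:thin} shows that every component of $V_i$ is a leaf for large $i$. The last assertion follows by compactness, since no leaf of $U_j$ is a leaf of $U_l$.
\end{proof}

Let $\rho:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,c_1]$ and to $0$ on $[2c_1,\infty)$. Set
\[
\rho_j=\rho(T_j)\prod_{l\neq j}\big(1-\rho(T_l-c_1)\big).
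\]
At each point of $\mathcal P$, at most one $\rho_j$ is nonzero.

\begin{clai}
There is $\mu_0>0$ such that the following holds for small $\eps$, all $j,s$, and $0\leq\mu\leq\mu_0$. Near each critical point of $E_{j,s}-\mu\rho_j$ with $|E_{j,s}-L|\leq1$, the function $\rho_j$ is identically $0$ or identically $1$.
\end{clai}
\begin{proof}[Proof of the claim]
Such a point $u$ is critical for $E_{j,s}+\sum\mu_lT_l$, for some constants $|\mu_l|\leq C\mu$. This functional has the form $\sigma^{-1}\int e_\eps(u)\,\omega\,d\mu_{h'}$, where the metric $h'$ and the weight $\omega$ are smoothly close to $h_{j,s}$ and $1$. So $u$ solves the Allen--Cahn equation on the double of $(Y\times S^1,h'+\omega^2d\varphi^2)$. Given counterexamples with $\eps,\mu\to0$, Theorem \ref{theo:AC}(1) yields a limit $V\times S^1$, with $V$ as in the previous claim and $T_l(u)\to T_l(V)$ for all $l$. Either alternative in that claim gives a contradiction.
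\end{proof}

\emph{Step 3: Local homology.} The masses of sums of leaves form a closed null set, by Sard's theorem applied to sums of the area functions of the leaves. Choose $0<\eta\leq\frac14\min\{\mu_0,1\}$ with $L\pm\eta$ outside this set. By Theorem \ref{theo:AC}(1) and the first claim, there is $\tau_0\in(0,\eta/4)$ such that, for small $\eps$, no critical point of any $E_{j,s}$ with $\rho_j=1$ has energy within $4\tau_0$ of $L\pm\eta$.

Fix such an $\eps$ with $|c_\eps(p)-L|<\eta/2$. Critical values have measure zero, by Lyapunov--Schmidt reduction and Sard's theorem. So we can choose $a$ and $b$, within $\tau_0$ of $L-\eta$ and $L+\eta$ respectively, which are regular values of $E_\eps$ and of each $E_{j,1}$. Put
\begin{gather*}
F_{j,s}=E_{j,s}+4\eta(1-\rho_j),\qquad X_{j,s}=\{F_{j,s}<b\},\qquad A_{j,s}=\{E_{j,s}<a\},\\
G_{j,s}=H_p(X_{j,s}\cup A_{j,s},A_{j,s})\cong H_p(X_{j,s},X_{j,s}\cap A_{j,s}).
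\end{gather*}
By the second claim, where $|E_{j,s}-L|\leq1$, a convex combination of $dE_{j,s}$ and $dF_{j,s}$ can vanish only at a critical point of $E_{j,s}$. For small $\mu_0$ these combinations are uniformly elliptic, so they satisfy the Palais--Smale condition jointly. A partition of unity therefore gives a pseudo-gradient flow for $E_{j,s}$ which also decreases $F_{j,s}$ in the region $|E_{j,s}-L|\leq\frac12$. Both decrease at a definite rate there, outside any prescribed neighborhood of the critical set. For $s=0$ one flow works for all $j$.

We show that $G_{j,s}$ does not depend on $s$. Drop $j$ from the notation, and consider the pairs
\[
P(s,\tau)=\big(\{F_s<b+\tau\},\ \{F_s<b+\tau,\ E_s<a+\tau\}\big),\qquad|\tau|\leq\tau_0.
\]
By excision, adjoining $\{E_s<a-2\tau_0\}$ to both sets does not change the homology, and the enlarged sets are forward invariant. On $\{F_s\leq b+\tau_0,\ E_s\geq a-2\tau_0\}$ we have $\rho_j>0$. So the critical points there have $F_s=E_s\in(a+3\tau_0,b-3\tau_0)$. The flow thus carries the enlarged pair for $\tau_0$ into the one for $-\tau_0$ in finite time. It follows that all inclusions $P(s,\tau)\subset P(s,\tau')$ induce isomorphisms. For $s'$ near $s$,
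\[
P(s,-\tau_0)\subset P(s',-\tau_0/3)\subset P(s,\tau_0/3)\subset P(s',\tau_0),
\]
so $G_s\cong G_{s'}$, as required.

\emph{Step 4: Conclusion.} We use a standard fact. Let $O'\subset O$ be open forward invariant sets, lying between the sublevel sets at $a$ and $b$, with no critical points on their boundaries. If $H_p(O,O')\neq0$, then $O\setminus O'$ contains a critical point satisfying \eqref{eq:p}. Indeed, a $C^2$-small perturbation near the compact critical set makes the functional Morse \cite{MarinoProdi,Chang}. The Morse inequalities give a critical point of index $p$, and we let the perturbation tend to zero.

Suppose that $G_{j,1}\neq0$ along a sequence $\eps\to0$. We then obtain a $p$-interface for $h_{j,1}$, of mass at most $L+1$, which is a sum of leaves of $U_j$. This contradicts Lemma \ref{lemm:model} and the hypothesis on the areas. So $G_{j,0}=0$ for all $j$ once $\eps$ is small.

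Let $A=\{E_\eps<a\}$ and $O'=A\cup\bigcup_jX_{j,0}$. The sets $X_{j,0}\setminus A$ are pairwise disjoint, so $H_p(O',A)=\bigoplus_jG_{j,0}=0$ by Mayer--Vietoris. On the other hand $H_p(\{E_\eps<b\},A)\neq0$, because $a<c_\eps(p)<b$. The exact sequence of the triple gives $H_p(\{E_\eps<b\},O')\neq0$. Hence there is a critical point satisfying \eqref{eq:p}, with energy in $(a,b)$, at which every $\rho_j$ vanishes. By the first claim, a limit of such points is not a sum of leaves of any $U_j$.
\end{proof}

\subsection{Cylindrical ends}\label{sec:ends}
Let $(N,g)$ be compact and connected, with minimal or empty boundary. Suppose that the boundary components $S$ have disjoint \emph{collars} $S\times[0,d)$, each the restriction of a slab with $H\geq0$; here $d$ may depend on $S$. Let $\beta>0$ be at least the area of every $S$.

Extend $g$ to a smooth metric $\bar g=\psi^2dt^2+g_t$ on $S\times(-\infty,d)$ which equals $dt^2+g_0$ for $t\leq-1$. Write $d\mu_{g_t}=e^\phi d\mu_{g_0}$. Then $\phi$ vanishes to second order at $t=0$, and $\phi,\partial_t\phi\geq0$ for $t\geq0$. Let $Y_i$ be $N$ with the ends $S\times[-i,0]$ attached, and set
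\[
h_i=e^{2f_i}\bar g,\qquad kf_i=(\chi(it)-1)\phi+\delta_i\zeta_i(t),
\]
with $f_i=0$ off the ends and collars. Here $\chi$ is nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The smooth function $\zeta_i$ vanishes for $t\geq d$, has $\zeta_i'>0$ on $(-i,d)$, is independent of $i$ for $t\geq-1$, and equals a constant plus $(t+i)^2$ near $-i$. We choose $\delta_i>0$ with $\delta_i\|\zeta_i\|_{C^2}\to0$.

The leaves now have volume form $e^{\chi(it)\phi+\delta_i\zeta_i}d\mu_{g_0}$. So their mean curvature $H_i$ is positive for $-i<t<d$. For $t\leq0$ they have area at most $\beta$, and $H_i\to0$ uniformly. The boundary of $Y_i$ is a mirror. The $f_i$ are bounded in $C^2$, and tend to zero in $C^1(N)$ and smoothly on compact subsets of $\Int N$.

\begin{lemm}\label{lemm:width}
We have $cp^{1/n}\leq L_p(Y_i,h_i)\leq p\beta+C$. The constants are independent of $p$ and $i$, and are uniform under small perturbations of $g$ that preserve the hypotheses above.
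\end{lemm}
\begin{proof}
Both bounds follow the ideas of \cite{Guth,GG,Song}. Choose $p$ disjoint balls of radius $cp^{-1/n}$ in $\Int N$. If a sublevel set carries the generator of $H_p(\mathcal P)$, its lift admits no odd map to $S^{p-1}$. So it contains a function with mean zero on every ball. As $\eps\to0$, such functions subconverge to a $\pm1$-valued function whose jump set has area at most $L_p$ \cite{Modica}. The relative isoperimetric inequality in the balls gives the lower bound.

For a nonzero real polynomial $P$ of degree at most $p$, with set of complex roots $Z$, put
\[
v_P(x)=\operatorname{sign}P(x)\cdot\HH(\dist(x,Z)/\eps),\qquad\HH(\infty)=1.
\]
The map $P\mapsto v_P$ is odd and continuous into $H^1_{\mathrm{loc}}(\RR)$. Also $e_\eps(v_P)\leq\eps^{-1}\sum_{z\in Z}\HH'((x-\operatorname{Re}z)/\eps)^2$, so $E_\eps(v_P)\leq p$.

Divide $N\cup(\partial N\times[-1,0])$ into finitely many bi-Lipschitz cubes, and subdivide each into cubes of side $1/m$. Define a discontinuous function $x$ on $Y_i$ as follows. On each small cube it is a coordinate function, and on each $S\times[-i,-1]$ it is arclength in the $t$-direction. Add constants so that the ranges of $x$ on the different pieces are disjoint. On each piece, the energy of $v_P\circ x$ is at most $\max\{Cm^{-k},\beta\}$ times the energy of $v_P$ on the range. Fix $m$ with $Cm^{-k}\leq\beta$.

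Finally, multiply $v_P\circ x$ by $\min\{1,\dist(\cdot,K)/\eps\}$, where $K$ is the union of the faces of the small cubes. As $\eps\to0$, this adds at most a constant independent of $p$ and $i$ to the energy. We get an odd map $S^p\to H^1(Y_i)\setminus\{0\}$ with energy at most $p\beta+C$.
\end{proof}

\begin{lemm}\label{lemm:confine}
Let $V_i$ be $p$-interfaces in $(Y_i,h_i)$, with $p$ fixed and bounded mass. For large $i$, their supports lie in a fixed compact subset of $\Int N$, and no component is contained in a collar.
\end{lemm}
\begin{proof}
Let $\Sigma_i$ be a component of the support in the double. By Lemma \ref{lemm:mirror} it is not a component of $\partial Y_i$. Since $H_i>0$, the maximum principle at a maximum of $t$ shows that it is not contained in the double of $S\times[-i,d)$. So, up to reflection, it contains a point of $N$ outside the collars. Its mean curvature for $\bar g$ is bounded, hence so is its diameter.

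Now \eqref{eq:div} with $\xi=-(e^{-Ct}-1)_+$ gives
\[
\int_{\Sigma_i\cap\{t<0\}}\theta^2\leq C\sup_{t\leq0}|H_i|\to0.
\]
By Lemma \ref{lemm:tilt}, $t\geq-o(1)$ on $\Sigma_i$. In particular its mean curvature for $\bar g$ tends to zero. Any subsequential limit is therefore a stationary integral varifold, with connected support contained in $N$ but not in $\partial N$. By White's maximum principle \cite[Theorem 4]{White:max}, a stationary integral varifold in $N$ is the sum of one supported on $\partial N$ and one whose support is disjoint from $\partial N$. So the limit misses $\partial N$. The lemma follows from Hausdorff convergence of the supports.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:slab}]
Let $Z\subset(a,b)$ be the compact set of non-isolated zeros of $H$. At these, $H$ vanishes to infinite order in $t$. If $a'<b'$ and $H(a')>0>H(b')$, then by (3) the maximum of the area on $[a',b']$ is attained in $Z$. So $N$ is rigid, by Taylor's theorem.

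Choose cutoff functions $0\leq\chi_\nu(t)\leq1$ which vanish within distance $1/\nu$ of $Z$, equal $1$ beyond distance $3/\nu$, and satisfy $|\chi_\nu^{(l)}|\leq C_l\nu^l$. Keeping $\psi$ and $g_a$ fixed, change the $g_t$ conformally so that the mean curvature becomes $\chi_\nu H$. The resulting metrics $g^\nu$ converge smoothly to $g$, because $H$ is flat on $Z$. They are uniformly rigid, and all their minimal leaves are monotonic. By (2), there are $\alpha>\beta$ such that, for large $\nu$, the boundary leaves have area at most $\beta$ and the interior minimal leaves have area at least $\alpha$.

Take collars of a small fixed length $d$, so that $U=\Sigma\times[a+2d,b-2d]$ is a band containing all interior minimal leaves. With the constants of Lemma \ref{lemm:width}, fix $p$ such that
\[
cp^{1/n}>2\qquad\text{and}\qquad p\alpha>\Lambda:=p\beta+C+1.
\]
Attach ends to $(N,g^\nu)$, and apply Proposition \ref{prop:count} and Lemma \ref{lemm:confine}. For large $i$ we find an $h_i$-minimal hypersurface which is not a leaf. It has area at most $\Lambda$ and index at most $2p$, and lies in a compact subset of $\Int N$ independent of $i$.

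By Lemma \ref{lemm:thin} this hypersurface meets $U$. If the oscillation of $t$ on it is less than $d$, it therefore lies in the region where $h_i=g^\nu$. By the same lemma, the oscillation is bounded below independently of $i$ and $\nu$. Let $i\to\infty$, and then $\nu\to\infty$. The limit is a minimal hypersurface in $(N,g)$ on which $t$ is not constant. It misses $\partial N$ by the maximum principle.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

\begin{lemm}\label{lemm:osc}
Let $\Gamma\subset M$ be stable and not monotonic. Then its foliation contains slabs $N_j\subset M$ shrinking to $\Gamma$, with boundary minimal and contracting on the inner side, such that either
\begin{enumerate}
\item each $N_j$ has exactly one interior minimal leaf, or
\item there are minimal hypersurfaces $\Sigma_j\subset N_j$ with $\area(\Sigma_j)\to\infty$.
\end{enumerate}
\end{lemm}
\begin{proof}
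We may assume that $H$ changes sign infinitely often as $t\downarrow0$. Let $\mathcal A(t)$ be the area of the leaves. Suppose first that there are isolated zeros $t_j\downarrow0$ of $H$ which are local maxima of $\mathcal A$. Then the slabs between the two zeros adjacent to $t_j$ satisfy (1).

Otherwise, some $\hat\Gamma\times[0,\delta]$ is rigid, as in the proof of Theorem \ref{theo:slab}. Take $0<a'<b'$ near $0$ with $H(a')>0>H(b')$. Choose a regular value $y$ of $\mathcal A$ with
\[
\max\{\mathcal A(a'),\mathcal A(b')\}<y<\max_{[a',b']}\mathcal A.
\]
Take a component of $\{\mathcal A>y\}\cap(a',b')$, and enlarge it on both sides up to the nearest zeros of $H$. The resulting slab satisfies the hypotheses of Theorem \ref{theo:slab}, so it contains a minimal hypersurface which is not a leaf. These slabs shrink to $\Gamma$ as $b'\to0$. By Lemma \ref{lemm:thin}, the areas of the hypersurfaces tend to infinity.
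\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that the minimal hypersurfaces in $M$ have bounded area. By Theorem \ref{theo:SS}(1), some stable $\Gamma$ is not monotonic, and we must be in case (1) of Lemma \ref{lemm:osc}. By compactness, for large $j$ every stable minimal hypersurface in $N_j$ is a small graph over $\hat\Gamma$, hence a leaf. A hypersurface with a contracting side is stable, and the one interior minimal leaf of $N_j$ has no contracting side. So $N_j$ is a weak core, contradicting Theorem \ref{theo:SS}(2).
\end{proof}

\section{Proof of Theorem \ref{theo:index}}\label{sec:index}

In this section $n=3$, and $A$ denotes the second fundamental form. We first show that it suffices to bound the sum of index and nullity from below by a multiple of the area. We then find a region to which Proposition \ref{prop:count} applies.

\begin{lemm}\label{lemm:bounded}
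Let $\Sigma_j\subset M^3$ be minimal surfaces with $\ind(\Sigma_j)\leq I$ and $\area(\Sigma_j)\to\infty$.
\begin{enumerate}
\item The $\Sigma_j$ do not lie in shrinking neighborhoods of a fixed minimal surface $\Gamma$.
\item If the $\Sigma_j$ are two-sided, then $\nul(\Sigma_j)/\area(\Sigma_j)\to0$.
\end{enumerate}
\end{lemm}
\begin{proof}
We may pass to subsequences. By \cite[Theorem 1.17 and Corollary 1.19]{CKM}, there are at most $I$ small balls with the following properties. The curvature of $\Sigma_j$ is uniformly bounded except on certain components of its intersection with the balls, and these have bounded total area, genus and number of boundary curves. Moreover, surgery inside the balls produces closed embedded surfaces $\tilde\Sigma_j$, with bounded curvature and boundedly many components, which converge smoothly to the limit lamination of the $\Sigma_j$.

If (1) fails, this lamination is $\Gamma$. Each component of $\tilde\Sigma_j$ is embedded, so it covers $\Gamma$ at most twice. Thus the area of $\Sigma_j$ is bounded outside the balls, and by monotonicity also inside them, a contradiction.

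For (2), let $\tilde g=(1+\frac12|A|^2)g|_{\Sigma_j}$, with area measure $\tilde\mu$. Let $B_R(x)$ denote intrinsic balls for $g$. The description above and the Gauss--Bonnet theorem give
\begin{equation}\label{eq:ball}
\tilde\mu(B_R(x))\leq C(R),
\end{equation}
uniformly in $x$ and $j$. The unit normal is an isometric immersion of $(\Sigma_j,\tilde g)$ in the unit tangent bundle of $M$ with the Sasaki metric. By the Codazzi equation, its tension field with respect to $g$ is $O(1+|A|)$. So the immersion has bounded mean curvature, and $(\Sigma_j,\tilde g)$ satisfies a uniform Sobolev inequality \cite{MS}. The Jacobi equation has bounded potential when written in $\tilde g$. By Moser iteration, $\sup u^2\leq C\int u^2d\tilde\mu$ for Jacobi fields $u$. Hence the kernel $K_j(x,y)$ of the $L^2(\tilde\mu)$-projection onto the Jacobi fields satisfies
\[
|K_j|\leq C,\qquad\nul(\Sigma_j)=\int K_j(y,y)\,d\tilde\mu(y).
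\]

\begin{clai}
For each $R$ there is $R'$ such that $\int_{B_R(x)}K_j(y,y)\,d\tilde\mu\leq2$ whenever $B_{R'}(x)\subset\Sigma_j$ is stable.
\end{clai}
\begin{proof}[Proof of the claim]
Otherwise, Schoen's curvature estimates \cite{Schoen} let us take a pointed intrinsic limit of counterexamples with $R'\to\infty$. It is complete, connected and stable, so it carries a positive solution or supersolution of the Jacobi equation. A cutoff argument then shows that its $L^2$ Jacobi fields form a space of dimension at most one. The kernels converge smoothly to a symmetric kernel $K$. Each $K(y,\cdot)$ is a Jacobi field, and $\int K(y,\cdot)^2d\tilde\mu\leq K(y,y)$ by Fatou's lemma. So $K=0$, or $K=\lambda\,\varphi\otimes\varphi$ with $\int\varphi^2d\tilde\mu=1$ and $\lambda\leq1$. Thus $\int K(y,y)\,d\tilde\mu\leq1$, a contradiction.
\end{proof}

By \eqref{eq:ball}, the diameter of $\Sigma_j$ tends to infinity. So for fixed $R\geq2$ and large $j$, every ball of radius $R/2$ has area at least $cR$. Hence $\Sigma_j$ is covered by at most $C\area(\Sigma_j)/R$ balls $B_R(x)$. There are at most $I$ disjoint unstable balls of radius $R'$, so the centers to which the claim does not apply lie within $2R'$ of at most $I$ points. Therefore
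\[
\nul(\Sigma_j)\leq C\area(\Sigma_j)/R+CI\cdot C(R+2R').
\]
Divide by the area, and let $j\to\infty$ and then $R\to\infty$.
\end{proof}

A \emph{cell} is a compact connected $3$-manifold with a local isometry to $M$, injective on the interior, whose boundary is minimal and contracting on the inner side. We count $M$ itself as a cell. A \emph{subcell} of $N$ is a cell whose interior lies in $\Int N$. By the maximum principle, whether a side is contracting does not depend on the foliation used.

\begin{lemm}\label{lemm:flow}
Let $\Omega\subset M$ be a compact connected domain with nonempty, strictly mean concave boundary. Then $\Omega$ lies in a cell $N_\Omega$ whose interior misses every minimal surface disjoint from $\Omega$. Each component of $\partial N_\Omega$ has smaller area than some component of $\partial\Omega$. Disjoint domains give cells with disjoint interiors.
\end{lemm}
\begin{proof}
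Expand $\Omega$ by the level set flow. By White \cite[Theorem 11.1]{White:flow}, the boundary either disappears or converges smoothly, with one or two sheets, to finitely many minimal surfaces. Let $N_\Omega$ be the metric completion of the open region swept out. The flow cannot pass a surface whose mean curvature vector is zero or points back toward $\Omega$. Hence the components of $\partial N_\Omega$ are stable, and contracting on the inner side. The other assertions follow from the avoidance principle and the decrease of area.
\end{proof}

Call a cell $N$ \emph{tame} if all stable minimal surfaces in its interior are monotonic. Let $\Gamma$ be one of them. The minimal leaves near $\Gamma$ are stable, since $\partial_tH=0$ on them. Continue the connected family of minimal leaves through $\Gamma$ as far as possible. By compactness and the maximum principle, it foliates a compact set $P\subset\Int N$, the \emph{plateau} of $\Gamma$. This is either $\Gamma$, an interval bundle, or all of $M$. Beyond each end of $P$ the foliation continues, and the area of the leaves is monotone and not constant. We call the end \emph{ascending} or \emph{descending} accordingly. A \emph{peak} is a plateau with no ascending end.

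Every peak has arbitrarily small neighborhoods which are bands, with strictly mean concave or empty boundary. Only \eqref{eq:rigid} needs checking, and only if the peak is a single leaf $\{t=0\}$. In that case $tH\leq0$, while stability gives $\partial_tH(0)\geq0$. So $H=O(|t|^3)$, and $3k/2=3$.

\begin{defi}
A \emph{core} is a tame cell $N$, with collars $S\times[0,d)$ as in Section \ref{sec:ends}, such that:
\begin{enumerate}[(a)]
\item every subcell is obtained from $N$ by removing from each collar an initial part $S\times[0,t_S)$ with $0\leq t_S<d$;
\item if a peak meets the closure of a collar, it does so exactly in the leaf $t=d$, and the foliation of the collar continues to that of a band around the peak.
\end{enumerate}
\end{defi}

\begin{lemm}\label{lemm:core}
Every tame cell contains a core.
\end{lemm}
\begin{proof}
We use two consequences of the curvature estimates \cite{Schoen}, by which disjoint stable sheets are nearly parallel wherever they are close.
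\begin{enumerate}[(i)]
\item A connected region of sufficiently small volume with stable minimal boundary is an interval bundle with short fibers. Every stable minimal surface in it is nearly orthogonal to the fibers. Being embedded, it covers the base at most twice, so its area is at most three times that of a boundary component.
\item Let $S_j\to S$ be a smoothly convergent sequence of two-sided minimal surfaces. If the $\Gamma_j$ are stable, do not cross $S_j$, and satisfy $\dist(\Gamma_j,S)\to0$, then $\Gamma_j\to S$ smoothly. Indeed, by the Harnack inequality, the sheet of $\Gamma_j$ nearest to $S_j$ extends to a graph over all of $S_j$.
\end{enumerate}

Choose a subcell $N_0$ which minimizes the rank of the mod $2$ intersection pairing between closed curves and closed surfaces in its interior. This rank drops on passing from a cell to a subcell whose interior misses a non-separating surface. So that cannot happen among subcells of $N_0$. Choose subcells $N_0\supset N_1\supset\cdots$ such that $\vol(N_j)$ is within $1/j$ of the infimum over subcells of $N_{j-1}$. Every subcell of $N_j$ then has volume at least $\vol(N_j)-1/j$.

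Suppose first that $\vol(N_j)\to0$. By (i) and compactness, the $N_j$ shrink to a stable surface $\Gamma$, and for large $j$ all stable surfaces in $N_j$ are leaves of its foliation. There are no other minimal surfaces near $\partial N_0$, so $\Gamma\subset\Int N_0$, and $\Gamma$ is monotonic. As $\partial N_j$ is contracting, it follows that $N_j=\{a_j\leq t\leq b_j\}$ with $a_j<0<b_j$ and $tH\leq0$. The only peak in $N_j$ is $\Gamma$. So $N_j$ is a core, with the components of $N_j\setminus\Gamma$ as collars.

Suppose next that the volumes are bounded below. Fix $j_0$ large, and let $N'$ be a subcell of $N_{j_0}$. By (i), each component of $N_{j_0}\setminus\Int N'$ is a surface or a thin interval bundle. It must meet $\partial N_{j_0}$, since otherwise its middle surface would be non-separating. Thus $\partial N'$ consists of one graph over each component of $\partial N_{j_0}$. So $\partial N_j$ converges smoothly to a union of stable surfaces $S$. These are disjoint and two-sided in $N_{j_0}$, because the volumes do not tend to zero. For any subcells $N_j'\subset N_j$, the boundaries $\partial N_j'$ have the same limit, because $\vol(N_j\setminus N_j')\to0$. Hence for large $j$ they consist of leaves of the foliations around the surfaces $S$.

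Near one such $S=\{t=0\}$, write $N_j=\{t\geq t_j\}$, where $t_j\uparrow0$. If all $t_j<0$, then $S$ is monotonic. In that case $H\geq0$ just below $0$, with $H>0$ at points tending to $0$. We distinguish two cases.
\begin{itemize}
\item If $H(t)>0$ for some arbitrarily small $t>0$, then $H\geq0$ just above $0$. Take the collar $\{t_j\leq t<t_*\}$, where $t_*>0$ is small and $H(t_*)>0$.
\item Otherwise all $t_j<0$. Take the collar $\{t_j\leq t<0\}$.
\end{itemize}
For large $j$, property (a) holds, since $H>0$ just above any boundary leaf of a subcell. By (ii), for small $t_*$ and large $j$, a stable surface in $N_j$ that meets the closed collar is a leaf. The plateau of a minimal leaf in the collar itself has an ascending end. This gives (b).
\end{proof}

For a core $N$, let $\beta$ be the largest area of a boundary component. If $\partial N=\emptyset$, let $\beta>0$ be smaller than the area of every minimal surface. Call a minimal surface in $\Int N$ \emph{essential} if it is unstable or is a leaf of a peak.

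\begin{lemm}\label{lemm:frankel}
In a core $N$:
\begin{enumerate}
\item two disjoint essential surfaces are leaves of the same peak;
\item every minimal surface in $\Int N$ is essential or is a leaf of a collar;
\item only finitely many peaks have a leaf of area below a given bound, and there is $\alpha>\beta$ with $\area(\hat\Gamma)>\alpha$ for every leaf $\Gamma$ of a peak.
\end{enumerate}
\end{lemm}
\begin{proof}
By (a), any two subcells have a common interior point. Also, the interior of a subcell meets every non-separating surface in $\Int N$, since surfaces in a collar separate.

(1) By the maximum principle, a minimal surface that misses one leaf of a plateau either is a leaf or misses the whole plateau. Unstable surfaces, and peaks other than $M$, have arbitrarily small neighborhoods with strictly mean concave boundary. So if (1) failed, Lemma \ref{lemm:flow} would give two subcells with disjoint interiors.

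(2) Let $P$ be a plateau with an ascending end. At or arbitrarily near this end there is a minimal leaf $S$ which is contracting on the side away from $P$. If $S$ separates $N$, that side is a subcell. By (a), $P$ then lies in a collar, and by Lemma \ref{lemm:thin} it consists of leaves of the collar.

Suppose that $S$ does not separate. Minimize area among mod $2$ cycles that do not cross $S$ and have odd intersection with a fixed loop meeting $S$ once. We obtain a non-separating minimal surface $S'\subset\Int N$, equal to $S$ or disjoint from it. If $S'$ were essential, Lemma \ref{lemm:flow} would give a subcell whose interior misses $S$. So $S'$ is stable, and its plateau has an ascending end. If $S'$ is one-sided, this is the only end. If it is two-sided, the other end is also ascending, because $S'$ minimizes area. In either case, cutting along contracting leaves at or near the ends gives a subcell whose interior misses $S'$. This is a contradiction.

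(3) Leaves of bounded area in distinct peaks would subconverge to a monotonic surface. The foliation near such a surface meets at most one peak in a leaf, which proves finiteness. It remains to show that $\area(\hat\Gamma)>\beta$ when $\partial N\neq\emptyset$. Apply Lemma \ref{lemm:flow} to a band around the peak. The boundary components of the resulting subcell have area less than $\area(\hat\Gamma)$. By (a), one of them has area at least $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:index}]
If $M$ is not tame, apply Lemma \ref{lemm:osc}. In case (2) we are done, by Lemma \ref{lemm:bounded}(1). In case (1), for large $j$, every stable surface in $N_j$ is a leaf, by fact (i) above and compactness. The interior minimal leaf is isolated, so $N_j$ is tame. By Lemma \ref{lemm:core}, we may thus assume that $M$ contains a core $N$.

Form $(Y_i,h_i)$ as in Section \ref{sec:ends}. Fix $p$ so large that $cp^{1/3}>2$ and $p\alpha>\Lambda:=p\beta+C+1$. Let $U_1,\dots,U_J$ be bands around the peaks that have a leaf of area at most $\Lambda$. Take them so close to the peaks that no two share a leaf, and $\area(\hat\Gamma)>\alpha$ for all their leaves. They are also bands for $h_i$ when $i$ is large, with \eqref{eq:rigid} uniform in $i$. Indeed, by (b), the term added to $H$ on a collar has the same weak sign as $H$, and it vanishes to infinite order at the peak. Proposition \ref{prop:count} gives $p$-interfaces $V_i$, of mass between $cp^{1/3}-1$ and $\Lambda$, which are not sums of leaves of any one $U_l$.

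By Lemma \ref{lemm:confine}, along a subsequence each component of $V_i$ converges to a minimal surface in $\Int N$ which is not a leaf of a collar. These limits are essential by Lemma \ref{lemm:frankel}(2). Any two of them are equal or disjoint, since they are limits of disjoint surfaces.

If all the limits were stable, they would be leaves of one peak, by Lemma \ref{lemm:frankel}(1). By Lemma \ref{lemm:thin}, $V_i$ would then be a sum of leaves of one $U_l$ for large $i$. So some limit $\Sigma^{(p)}$ is unstable. By Lemma \ref{lemm:frankel}(1) there is no other limit. Two components cannot both converge to $\Sigma^{(p)}$, as that would produce a positive Jacobi field on $\hat\Sigma^{(p)}$. Hence, for large $i$, the support of $V_i$ is a single unstable surface, which converges smoothly to $\Sigma^{(p)}$ with multiplicity one.

Apply Theorem \ref{theo:AC}(3) on the double of $Y_i$, or on $Y_i$ itself if it is closed. It shows that $V_i$ is two-sided, has multiplicity one, and has index plus nullity at least $p/2$. Passing to the limit, $\Sigma^{(p)}$ is two-sided and
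\[
cp^{1/3}-1\leq\area(\Sigma^{(p)})\leq p\beta+C+1,\qquad\ind(\Sigma^{(p)})+\nul(\Sigma^{(p)})\geq p/2.
\]
Thus $\area(\Sigma^{(p)})\to\infty$ as $p\to\infty$. By Lemma \ref{lemm:bounded}(2), no subsequence has bounded index.
\end{proof}

\end{document}
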